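\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathrm M}
\newcommand{\Q}{\mathrm Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\sg}{\mathsf g}

\begin{document}

\title[Elliptic Fourier transformation and S-duality]
{A multivariate elliptic Fourier transformation \\ and S-duality of superconformal indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We invert an elliptic Fourier transformation in any number of variables by means of
contiguous relations involving theta functions with two different nomes. We then prove
generalized S-duality for the full superconformal index of the class $\mathcal S$ theories
of type $A_{N-1}$, for all $N$. The Argyres--Seiberg--Gaiotto integral equation for the
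index of the theory $T_N$ has a unique solution. This solution is given by an explicit
iterated integral, is symmetric in the three punctures, and is associative. We also prove
the predicted Weyl group symmetries of the indices of punctured spheres, including the
$E_6$, $E_7$, and $E_8$ symmetries in every rank. The statements on indices hold for
$0<|t|<1$ and sufficiently small nomes $p,q$, and hence to all orders in $p$ and $q$.
\end{abstract}

\maketitle

\tableofcontents

\section{Superconformal indices of class $\mathcal S$}

Generalized S-duality was discovered by Gaiotto \cite{G}, who extended an example of
Argyres and Seiberg \cite{AS}. It attaches a four-dimensional field theory, said to be of
class $\mathcal S$ and type $A_{N-1}$, to an integer $N\geq2$ and a punctured surface.
The superconformal index of such a theory depends on three parameters $p,q,t$. As observed
in \cite{GPRR,GRRY}, the duality predicts identities for elliptic hypergeometric
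integrals, and these can be stated without reference to physics.

Let $t=s^2$, $0<|s|<1$, $|p|,|q|<1$, and $|pq|<|t|$. We use the functions
$$
\theta(x;p)=(x;p)_\infty(p/x;p)_\infty,\qquad
\Gamma(x)=\prod_{i,j=0}^\infty\frac{1-p^{i+1}q^{j+1}/x}{1-p^iq^jx},
$$
where $(x;p)_\infty=\prod_{j\geq0}(1-xp^j)$. They satisfy
\begin{equation}\label{gam}
\begin{gathered}
\Gamma(qx)=\theta(x;p)\Gamma(x),\qquad \Gamma(px)=\theta(x;q)\Gamma(x),\qquad
\Gamma(x)\Gamma(pq/x)=1,\\
\theta(px;p)=\theta(1/x;p)=-x^{-1}\theta(x;p).
\end{gathered}
\end{equation}
Several arguments, or an exponent $\pm1$, indicate a product of gamma functions.
A capital letter denotes the product of the entries of a tuple, $Z=z_1\cdots z_n$.
The hypermultiplet and the $SU(n)$ vector multiplet contribute the factors
\begin{equation}\label{HD}
H(x|y)=\prod_{i,j}\Gamma\bigl(s(x_i/y_j)^{\pm1}\bigr),\qquad
\Delta(z)=\frac{\kappa^{n-1}}{n!}\prod_{i\neq j}\frac1{\Gamma(z_i/z_j,\,tz_i/z_j)},
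\end{equation}
where $\kappa=(p;p)_\infty(q;q)_\infty/\Gamma(t)$. We also set $H(x)=H(x|1)$.
The unit circle is denoted by $\T$. Integrals over $\T^n$ and over the cosets
$\{z\in\T^n: Z=A\}$ are taken with the invariant measure $dz$ of total mass one.

The basic theory $T_N$ corresponds to the sphere with three full punctures. Its index
should be a function $T_N(x,y,z)$ of $x,y,z\in\T^N$ with $XYZ=1$, unchanged when the
three tuples are multiplied by scalars whose product is $1$. For $N>2$, it is defined only
implicitly, by the Argyres--Seiberg--Gaiotto equation
\begin{multline}\label{ASG}
\int T_N\bigl(x,y^{-1},(1,z^{(N-1)})\bigr)
\prod_{j=1}^{N-1}H(z^{(j-1)}|z^{(j)})\,\Delta(z^{(j)})\,dz^{(j)}\\
=\int\prod_{j=1}^{N-1}H(u^{(j-1)}|u^{(j)})\prod_{j=1}^{N-2}\Delta(u^{(j)})\,du^{(j)}.
\end{multline}
Here $a_1,\ldots,a_{N-1}\in\T$ are arbitrary subject to $Y=a_1\cdots a_{N-1}X$.
The tuple $z^{(j)}\in\T^j$ has the product $a_1\cdots a_j$, and the tuple
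$u^{(j)}\in\T^N$ has the product $a_1\cdots a_jX$, with $u^{(0)}=x$ and $u^{(N-1)}=y$.
The S-duality conjecture for the index states that \eqref{ASG} has a solution which is
symmetric in the entries of each argument and under permutations of the three arguments,
and that
\begin{equation}\label{assoc}
\int T_N(x^{(1)},x^{(2)},y)\,T_N(y^{-1},x^{(3)},x^{(4)})\,\Delta(y)\,dy
\end{equation}
is symmetric in $x^{(1)},\ldots,x^{(4)}$. The indices of certain spheres should have
further hidden symmetries. For instance, $T_3$ should be invariant under the Weyl group
of $E_6$.

For $N=2$, the conjecture is a theorem of van de Bult \cite{vdB}. For $N=3$, Gadde,
Rastelli, Razamat, and Yan \cite{GRRY} solved \eqref{ASG} by the inversion formula of
Spiridonov and Warnaar \cite{SW}, and tested the $E_6$ symmetry and associativity in a
series expansion. The same inversion was applied to the $E_7$ theory in \cite{AMS}.
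For general $N$, an eigenfunction expansion of the index was proposed in \cite{GRRY2} for
$p=0$, and was derived in \cite{GRR} for all parameters under the assumption of S-duality.
Rigorous constructions exist for the objects behind the two limits $t=q$ \cite{Ar} and
$p=q=0$ \cite{BFN}. For the full index, the strongest result known to us is the
following theorem of Rains and Rosengren \cite[Theorem 3.1]{RR}, conjectured in
\cite{GRRY}: for $x,y\in\T^N$ and $a,a'\in\T$ with $Y=aa'X$,
\begin{equation}\label{RR}
\int_{Z=aX}H(x|z)H(z|y)\Delta(z)\,dz=\int_{Z=a'X}H(x|z)H(z|y)\Delta(z)\,dz
\end{equation}
(their $t$ is our $pq/t$). It shows that the right-hand side of \eqref{ASG} is symmetric
in the $a_j$, but it does not produce the function $T_N$.

We prove the conjecture for all $N$. Below, ``small $p,q$'' means $|p|,|q|<\delta$, where
$\delta>0$ depends on $N$ and can be chosen locally uniformly in $s$. For $0<|t|<1$ and
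small nonzero $p,q$, we obtain the following statements.

\smallskip
(A) \emph{Equation \eqref{ASG} has exactly one solution that is smooth and symmetric in
$z^{(N-1)}$. It is holomorphic in $s,p,q$, also at $pq=0$. It is obtained from the
right-hand side by $N-2$ applications of the explicit formula \eqref{inv}.}

\smallskip
(B) \emph{This solution has all the permutation symmetries listed above, and
\eqref{assoc} is symmetric. It extends to a system of indices \eqref{index}, for all
genera and all types of punctures satisfying the convergence condition \eqref{conv}.
The system is compatible with gluing and reproduces the linear quiver integrals
\eqref{quiver}.}

\smallskip
(C) \emph{The index of a punctured sphere is invariant under the Weyl group generated by
the balanced nodes of its star-shaped graph. In particular, the indices of the $E_6$,
$E_7$, and $E_8$ theories of any rank are invariant under the respective Weyl groups.}
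\smallskip

Our starting point is the work of Derkachov and Spiridonov \cite{DS}, who analyzed the
kernel of the univariate elliptic Fourier transformation through its contiguous relations
in the two nomes. We apply this idea to the multivariate operators in the left-hand side
of \eqref{ASG}. Once they are inverted, an identity for the indices can be verified after
these operators have acted, and it then becomes elementary. The outside results used in
the proofs are \eqref{RR} and standard properties of the Hall--Littlewood polynomials.

\section{An integral operator and its contiguous relations}

In this section and the next, we assume that $0<|p|,|q|<|t|$. We fix $A\in\T$ and set
$\mathcal Y=\{y\in\T^n:Y=A\}$. For a smooth symmetric function $f$ on $\mathcal Y$, let
\begin{equation}\label{M}
[\M_n(A)f](w)=\int_{\mathcal Y}H(w|y)f(y)\Delta(y)\,dy,\qquad w=(w_1,\ldots,w_{n-1}).
\end{equation}
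This function is holomorphic for $|s|<|w_j|<|s|^{-1}$. For $n=1$, it is the value $f(A)$.
For $n=2$ and $A=1$, it is the elliptic Fourier transform \cite{Sp} of
$f/\Gamma(ty_1^{\pm2})$, denoted in \cite{DS} by $\M(g)$ with $s=e^{-2\pi\mathrm ig}$.

Let $n\geq2$, and fix $z\in\mathcal Y$ with distinct entries. For the rest of this
section, $w$ is a single variable. We set
$$
\zeta_p(x)=x\frac{d}{dx}\log\theta(x;p),\qquad
\xi^p_i(w)=\zeta_p\Bigl(\frac{w}{sz_i}\Bigr)-\zeta_p\Bigl(\frac{sw}{z_i}\Bigr),
$$
and define $\xi_i^q$ in the same way. Since $\zeta_p(px)=\zeta_p(x)-1$, we have
$\xi_i^p(pw)=\xi_i^p(w)$ and $\xi_i^q(qw)=\xi_i^q(w)$.

For $y\in\mathcal Y$, the function $U(x)=\prod_m\theta(x/y_m;p)/\theta(x/z_m;p)$ is
invariant under $x\to px$, because $Y=Z$. Its partial fraction expansion is
$U(x)=c_0+\sum_{i=1}^nc_i\zeta_p(x/z_i)$, where
\begin{equation}\label{ci}
c_i(y)=-\frac{\prod_{m}\theta(z_i/y_m;p)}{(p;p)_\infty^2\prod_{m\neq i}\theta(z_i/z_m;p)},
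\qquad \sum_{i=1}^nc_i(y)=0.
\end{equation}
The contiguous relation that we need is
\begin{equation}\label{cont}
\frac{H(w|y)}{H(w|z)}\sum_{i=1}^nc_i(y)\,\xi_i^p(w)=B(w)-B(qw),
\end{equation}
where
$$
B(w)=\prod_{m=1}^n\frac{\Gamma(sw/y_m,\,qsy_m/w)}{\Gamma(sw/z_m,\,qsz_m/w)}.
$$
Indeed, by \eqref{gam} and $Y=Z$, the functions $B(w)$ and $B(qw)$ are equal to
$H(w|y)/H(w|z)$ multiplied by $U(w/s)$ and $U(sw)$, respectively.

Relation \eqref{cont} remains a total $q$-difference after multiplication by the functions
$\xi_j^q$ built from the second nome. Let $C$ be the cycle consisting of $\T$, small
positive circles around the points $z_m/s$, and small negative circles around the points
$sz_m$. We introduce the functionals
$$
\Pi_{ij}[F]=\int_C\frac{\xi_i^p(w)\,\xi_j^q(w)}{H(w|z)}\,F(w)\,\frac{dw}{2\pi\mathrm iw}.
$$
In the annulus $|s|\leq|w|\leq|s|^{-1}$, the function $1/H(w|z)$ is holomorphic, with
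simple zeros at all the points $s^{\pm1}z_m$. The only poles of $\xi_i^p$ and $\xi_i^q$
there are simple poles at $s^{\pm1}z_i$. Computing the residues, we find
\begin{equation}\label{Pi}
\Pi_{ij}[F]=\int_\T\frac{\xi_i^p(w)\xi_j^q(w)}{H(w|z)}F(w)\frac{dw}{2\pi\mathrm iw}
-\delta_{ij}\sum_{\pm}\frac{\kappa\,F(s^{\mp1}z_i)}
{\prod_{m\neq i}\Gamma\bigl((z_i/z_m)^{\pm1}\bigr)\Gamma\bigl(t(z_m/z_i)^{\pm1}\bigr)}.
\end{equation}
In this formula only, the upper signs give one term of the sum and the lower signs give
the other.

We write $\Pi_{ij}(y)=\Pi_{ij}[H(\cdot|y)]$. If no $y_m$ is equal to any $z_i$, then
\begin{equation}\label{null}
\sum_{i=1}^nc_i(y)\,\Pi_{ij}(y)=0,\qquad j=1,\ldots,n.
\end{equation}
To see this, note that $\xi_j^q(w)\theta(w/sz_j;q)\theta(qz_j/sw;q)$ is holomorphic on
$\C^*$. By \eqref{gam}, the function $B(w)\xi_j^q(w)$ is therefore a holomorphic
multiple of
$$
\prod_{m=1}^n\Gamma\Bigl(\frac{sw}{y_m},\frac{qsy_m}{w},\frac{w}{sz_m},\frac{qz_m}{sw}\Bigr).
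$$
Its poles lie in $q\mathcal P_0\cup\mathcal P_\infty$, where
$$
\mathcal P_0=\{sy_m,\,z_m/s\}_m\cdot p^{\Z_{\geq0}}q^{\Z_{\geq0}},\qquad
\mathcal P_\infty=\{y_m/s,\,sz_m\}_m\cdot p^{\Z_{\leq0}}q^{\Z_{\leq0}}.
$$
The cycle $C$ has winding number one around $0$ and $\mathcal P_0$, and zero around
$\mathcal P_\infty$. Hence $C$ and $qC$ have the same winding numbers around all the
singularities of $B\xi_j^q$. The integrals over them coincide, and \eqref{null} follows
from \eqref{cont}.

\section{The inversion relation}

For $w=(w_1,\ldots,w_{n-1})$, let $D_p(w|z)$ be the $n\times n$ determinant whose $i$th
row is $\bigl(\xi_i^p(w_1),\ldots,\xi_i^p(w_{n-1}),1\bigr)$, and define $D_q(w|z)$
similarly. We call $z\in\mathcal Y$ generic if its entries are distinct and no point of
$\mathcal Y$ has all its entries in a proper subset of $\{z_1,\ldots,z_n\}$. Generic
points are dense in $\mathcal Y$. We claim that \emph{for generic $z$,}
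\begin{equation}\label{inv}
f(z)\Delta(z)=\frac{(-1)^{n-1}}{(n!)^2}\int_{C^{n-1}}
\frac{D_p(w|z)\,D_q(w|z)}{H(w|z)}\,[\M_n(A)f](w)\prod_{j=1}^{n-1}\frac{dw_j}{2\pi\mathrm iw_j}.
\end{equation}

The right-hand side has the following meaning. We expand both determinants and apply the
functionals \eqref{Pi} in each variable. The evaluation points $z_i/s$ and $sz_i$ are
first replaced by $\varrho z_i/s$ and $sz_i/\varrho$, and then $\varrho$ increases to $1$.
Thus \eqref{inv} is a finite sum of integrals over tori. For $n=2$ and $A=1$, the
determinant $D_p$ is proportional to
$w^{-1}\theta(w^2;p)/\prod\theta(s^{-1}z_1^{\pm1}w^{\pm1};p)$, and we recover the kernel
of $\M(-g)$ found in \cite{SW}. For larger $n$, the pair of determinants plays a role
similar to that of the measure in Smirnov's treatment of dual Baxter equations \cite{Sm}.

To prove \eqref{inv}, we substitute \eqref{M} and interchange the integrations, which is
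allowed for $\varrho<1$. Since $H(w|y)=\prod_jH(w_j|y)$, the integral in \eqref{inv}
becomes
\begin{equation}\label{K}
(n-1)!\int_{\mathcal Y}\cK(y)f(y)\Delta(y)\,dy,\qquad
\cK=-\det\begin{pmatrix}\Pi(y)&\mathbf 1\\ \mathbf 1^{T}&0\end{pmatrix},
\end{equation}
where $\mathbf 1$ is the column of $n$ units. In other words, $\cK$ is the sum of all
cofactors of the matrix $\Pi(y)$. We determine its limit as a distribution on
$\mathcal Y$.

First, the limit exists. The off-diagonal entries of $\Pi(y)$ are smooth. The entry
$\Pi_{ii}(y)$ is a linear combination of
\begin{equation}\label{sing}
1,\qquad \prod_{m}(1-\varrho z_i/y_m)^{-1},\qquad \prod_{m}(1-\varrho y_m/z_i)^{-1},
\end{equation}
with coefficients that are smooth up to $\varrho=1$. Each term of $\cK$ contains diagonal
entries with distinct indices $i$, which form a proper subset $J\subset\{1,\ldots,n\}$.
By genericity, at any point of $\mathcal Y$ at most $n-1$ of the entries $y_m$ belong to
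$\{z_i:i\in J\}$. The arguments of these entries are part of a local coordinate system.
Locally, our term is therefore a sum of smooth multiples of tensor products of univariate
Cauchy kernels in different coordinates. Such products converge as distributions.

Next, the limit satisfies
\begin{equation}\label{cK}
c_i(y)\,\cK=0,\qquad i=1,\ldots,n.
\end{equation}
Indeed, we replace the $i$th row in \eqref{K} by the combination of the first $n$ rows
with the coefficients $c_1,\ldots,c_n$. By \eqref{ci}, the new row is
$(L_1,\ldots,L_n,0)$, where $L_j=\sum_mc_m\Pi_{mj}$. Expanding along it gives
$c_i\cK=\sum_jL_j\cK_{ij}$. The cofactor $\cK_{ij}$ has degree $n-2$ in the entries of
$\Pi$ and does not contain $\Pi_{jj}$, so the local description above applies to
$L_j\cK_{ij}$. The only singular term of $L_j$ is $c_j\Pi_{jj}$, and $c_j$ is divisible by
$\prod_m(1-z_j/y_m)$. In the limit, this factor cancels the Cauchy kernels \eqref{sing}
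with the index $j$. Consequently, $L_j\cK_{ij}$ tends to the distribution $\cK_{ij}$
multiplied by a smooth function. This function vanishes on a dense set by \eqref{null},
which proves \eqref{cK}.

The common zeros of $c_1,\ldots,c_n$ on $\mathcal Y$ are the $n!$ permutations of $z$.
Near $z$, we write $y_i=z_ie^{\mathrm i\vartheta_i}$ with $\sum_i\vartheta_i=0$. Then $c_i$
is $\vartheta_i$ multiplied by a nonvanishing smooth function. By \eqref{cK}, the
distribution $\cK$ is a multiple of the unit mass at $z$ in this neighborhood.

The unit mass is homogeneous of degree $1-n$ in $\vartheta$. To find its coefficient, we
can therefore replace $\vartheta$ by $\epsilon\vartheta$, multiply $\cK$ by
$\epsilon^{n-1}$, and let $\epsilon\to0$. The smooth entries do not contribute to this
limit. Since $(1-x)\Gamma(x)\to1/((p;p)_\infty(q;q)_\infty)$ as $x\to1$, formula
\eqref{Pi} gives
$$
\epsilon\,\Pi_{ii}\longrightarrow
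-\frac1{0+\mathrm i\vartheta_i}-\frac1{0-\mathrm i\vartheta_i}=-2\pi\delta(\vartheta_i).
$$
Any $n-1$ of the $\vartheta_i$ are coordinates, and we obtain
$\sum_i\prod_{j\neq i}(-2\pi\delta(\vartheta_j))$. This is $(-1)^{n-1}n$ times the unit
mass. As $\cK$ is symmetric in $y$, expression \eqref{K} tends to
$(-1)^{n-1}(n!)^2f(z)\Delta(z)$, and \eqref{inv} is proved. In particular,
\emph{the operator $\M_n(A)$ has no zero modes among smooth symmetric functions.}

We now form a chain of these operators. For a smooth symmetric function $f$ on $\T^k$,
we set
\begin{equation}\label{S}
[\mathrm S_kf](a_1,\ldots,a_k)=\int f(z^{(k)})
\prod_{j=1}^kH(z^{(j-1)}|z^{(j)})\,\Delta(z^{(j)})\,dz^{(j)},
\end{equation}
with the same domains as in \eqref{ASG}. For $a_1\cdots a_k=A$, we have
$\mathrm S_kf=\mathrm S_{k-1}\M_k(A)f$. Hence the restriction of $f$ to the coset with the
product $A$ is recovered from the values of $\mathrm S_kf$ with $a_1\cdots a_k=A$ by
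$k-1$ applications of \eqref{inv}. Rescaling all the integration variables by $u\in\T$
also gives
\begin{equation}\label{scale}
[\mathrm S_kf(u\,\cdot)](a_1,\ldots,a_k)=[\mathrm S_kf](ua_1,\ldots,ua_k).
\end{equation}

\section{The $\Q$-operator at $p=q=0$}

The right-hand side of \eqref{ASG} is the kernel of a product of the operators
\begin{equation}\label{Q}
[\Q(a)f](x)=\int_{Y=aX}H(x|y)f(y)\Delta(y)\,dy,\qquad x,y\in\T^N,
\end{equation}
which commute by \eqref{RR}. We first consider $p=q=0$, where $\Gamma(x)=1/(1-x)$.
Let $f$ be a symmetric Laurent polynomial in $n$ variables. For tuples $\alpha,\beta$ of
$n$ numbers in the unit disc, we define
\begin{equation}\label{E}
\mathsf E_{\alpha,\beta}[f]=\frac{\prod_{i,j}(1-\alpha_i\beta_j)}{n!}\int_{\T^n}
\frac{f(y)\prod_{i\neq j}(1-y_i/y_j)}{\prod_{i,j}(1-\alpha_i/y_j)(1-\beta_iy_j)}\,dy.
\end{equation}
This is a polynomial, symmetric in $\alpha$ and in $\beta$, and it satisfies
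\begin{equation}\label{freeze}
\mathsf E_{(\alpha,b),(\beta,1/b)}[f]=\mathsf E_{\alpha,\beta}[f(\,\cdot\,,b)],
\qquad b\in\C^*.
\end{equation}
Indeed, two applications of the Cauchy determinant give
$$
\mathsf E_{\alpha,\beta}[f]\prod_{i<j}(\alpha_i-\alpha_j)(\beta_i-\beta_j)
=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,f^\sigma
\prod_{j\neq\sigma(i)}(1-\alpha_i\beta_j).
$$
Here $f^\sigma$ is obtained from $f$ by replacing $y_i^m$ with $\alpha_i^m$ for $m\geq0$
and with $\beta_{\sigma(i)}^{-m}$ for $m\leq0$. The right-hand side is an antisymmetric
polynomial in $\alpha$ and in $\beta$, which proves the first assertion. If
$\alpha_n\beta_n=1$, only the terms with $\sigma(n)=n$ survive. In them, $y_n$ is simply
set equal to $\alpha_n$. The identity
$(1-\alpha_n\beta_i)(1-\alpha_i\beta_n)=(\alpha_i-\alpha_n)(\beta_i-\beta_n)$ then yields
\eqref{freeze}.

For integers $\lambda_1\geq\dots\geq\lambda_N$, the Hall--Littlewood polynomial is
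\begin{equation}\label{HL}
P_\lambda(x)=\frac1{b_\lambda}\sum_{\sigma\in S_N}\sigma\Bigl(x^\lambda
\prod_{i<j}\frac{1-tx_j/x_i}{1-x_j/x_i}\Bigr).
\end{equation}
Here $b_\lambda$ is the product of $\prod_{i=1}^m(1-t^i)/(1-t)$ over the multiplicities
$m$ of the entries of $\lambda$. It takes finitely many values, all nonzero. We write
$|\lambda|=\sum_i\lambda_i$ and $\|\lambda\|=\sum_i|\lambda_i|$, and $\lambda+m$ means
that $m\in\Z$ is added to each entry. We have
\begin{equation}\label{eig0}
\mathsf E_{sx,s/x}[P_\lambda]=s^{\|\lambda\|}P_\lambda(x).
\end{equation}
To prove this, we use the symmetry of the integrand to write $b_\lambda$ times the
left-hand side as
$$
J_\lambda(x)=\prod_{i,j}\Bigl(1-t\frac{x_i}{x_j}\Bigr)\int_{\T^N}
\frac{y^\lambda\prod_{i<j}(1-ty_j/y_i)(1-y_i/y_j)}
{\prod_{i,j}(1-sx_i/y_j)(1-sy_j/x_i)}\,dy.
$$
Inverting all $x_i$ and $y_i$ replaces $\lambda$ by $(-\lambda_N,\ldots,-\lambda_1)$, so we
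may suppose that $\lambda_1\geq0$. The integrand then vanishes at $y_1=0$, and the
integral over $y_1$ is the sum of residues at $y_1=sx_i$. At such a point, the numerator
factors containing $y_1$ cancel the denominator factors containing $x_i$ and $y_j$,
$j>1$. This gives
$$
J_\lambda(x)=\sum_{i=1}^N(sx_i)^{\lambda_1}\prod_{j\neq i}\frac{1-tx_j/x_i}{1-x_j/x_i}\;
J_{(\lambda_2,\ldots,\lambda_N)}(x_1,\ldots,\widehat{x_i},\ldots,x_N).
$$
By \eqref{HL}, the functions $s^{\|\lambda\|}b_\lambda P_\lambda$ satisfy the same
recurrence, and \eqref{eig0} follows by induction on $N$.

We also need four standard properties of these polynomials \cite[Chapter III]{Mac}.
They are a basis of the symmetric Laurent polynomials, with
\begin{equation}\label{orth0}
\frac1{N!}\int_{\T^N}P_\lambda(y)P_\mu(y^{-1})\prod_{i\neq j}
\frac{1-y_i/y_j}{1-ty_i/y_j}\,dy=\frac{\delta_{\lambda\mu}}{b_\lambda}.
\end{equation}
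Their principal specialization is
\begin{equation}\label{spec}
P_\lambda(s^{N-1},s^{N-3},\ldots,s^{1-N})=\frac{b_0}{b_\lambda}\,s^{-\langle\lambda\rangle},
\qquad \langle\lambda\rangle=\sum_{j=1}^{N-1}j(N-j)(\lambda_j-\lambda_{j+1}).
\end{equation}
By the Pieri rule, the product of $P_\lambda$ with an elementary symmetric polynomial
$e_k$, or with $e_N^{-1}$, is a combination of the $P_\mu$ with $\|\mu-\lambda\|\leq N$,
whose coefficients are bounded independently of $\lambda$. Finally, on compact subsets of
$(\C^*)^N$,
\begin{equation}\label{bound}
|P_\lambda(x)|\leq C_1(1+\lambda_1-\lambda_N)^{C_2}\max_{\sigma\in S_N}|x^{\sigma\lambda}|.
\end{equation}
This is because the expansion of the numerator in \eqref{HL} expresses
$b_\lambda P_\lambda$ through a bounded number of Schur functions, whose highest weights
are at a bounded distance from $\lambda$.

\section{Eigenfunctions of the $\Q$-operator}

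We now turn on the nomes. It is shown in \cite{RR} that the $\Q$-operators are
diagonalized, as formal series in $p$, by the elliptic Macdonald polynomials of
\cite{LNS}. In order to sum over all eigenfunctions, we need estimates that are uniform
in $\lambda$, and we construct the eigenfunctions directly.

We let $s$ range over a compact subset of $0<|s|<1$, and fix $\rho$ such that
$\rho\geq2|s|^{-N}$ on this subset. Let $K(x)=\prod_{i,j=1}^N\Gamma(tx_i/x_j)$. We claim
that \emph{for every sufficiently small $\epsilon>0$, and for $p,q$ small enough depending
on $\epsilon$, there are functions}
\begin{equation}\label{bP}
\bP_\lambda=P_\lambda+\sum_{\mu\neq\lambda}c_\mu P_\mu,\qquad
\sum_{\mu\neq\lambda}\rho^{\|\mu-\lambda\|}|c_\mu|=O(\epsilon),
\end{equation}
\emph{holomorphic in $s,p,q$, such that $\Psi_\lambda=K\bP_\lambda$ satisfies}
\begin{equation}\label{eig}
\Q(a)\Psi_\lambda=\phi_\lambda(a)\Psi_\lambda,\qquad
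\kappa\,\phi_\lambda(a)=\sum_{m\in\Z}\phi_{\lambda,m}a^m,\qquad
\phi_{\lambda,m}=s^{\|\lambda-m\|}\bigl(1+O(\epsilon)\bigr).
\end{equation}
\emph{The estimates and the range of $p,q$ are independent of $\lambda$ and $m$.}

Let $\mathcal B$ be the Banach space of series $\sum_\mu f_\mu P_\mu$ with
$\sum_\mu\rho^{\|\mu\|}|f_\mu|<\infty$. By \eqref{bound}, they converge uniformly for
$|s|^N\leq|x_i|\leq|s|^{-N}$. We consider the commuting operators
$\Q_m=\kappa\int_\T a^{-m}K^{-1}\Q(a)K\,da$. Setting $\gamma(x)=(1-x)\Gamma(x)$, so that
$1/\gamma(1)=(p;p)_\infty(q;q)_\infty$, we obtain from the definitions
\begin{equation}\label{Qm}
[\Q_mf](x)=\mathsf E_{\alpha,\beta}\bigl[(X/Y)^m\,G\,f\bigr],\qquad
G=\prod_{i,j=1}^N\frac{\gamma(\alpha_i/y_j)\,\gamma(\beta_iy_j)}
{\gamma(y_i/y_j)\,\gamma(\alpha_i\beta_j)},
\end{equation}
where $\alpha=sx$ and $\beta=s/x$.

The function $G$ is symmetric in $x$ and in $y$. As $p,q\to0$, it is holomorphic and tends
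to $1$ uniformly on any given compact subset of $(\C^*)^{2N}$. We expand it as
$G=1+\sum g_{\mathbf k\mathbf l}\,e^{\mathbf k}(x)e^{\mathbf l}(y)$ in monomials in
$e_1,\ldots,e_{N-1},e_N^{\pm1}$. By the Cauchy inequalities,
$\sum|g_{\mathbf k\mathbf l}|R^{\|\mathbf k\|+\|\mathbf l\|}\to0$ for every $R$. According
to \eqref{eig0},
$$
\Q_m=\mathrm D_m+\sum g_{\mathbf k\mathbf l}\,e^{\mathbf k}\,\mathrm D_m\,e^{\mathbf l},
\qquad \mathrm D_mP_\mu=s^{\|\mu-m\|}P_\mu.
$$
When $\mu$ is changed to $\mu'$, the number $\|\mu-m\|$ changes by at most $\|\mu-\mu'\|$.
The Pieri rule therefore shows that, for small $p,q$ and all $\nu$,
\begin{equation}\label{V}
\Q_mP_\nu=\sum_\mu s^{\|\mu-m\|}\bigl(\delta_{\mu\nu}+V^m_{\mu\nu}\bigr)P_\mu,\qquad
\sum_\mu\rho^{\|\mu-\nu\|}\sup_m|V^m_{\mu\nu}|\leq\epsilon.
\end{equation}
In particular, the $\Q_m$ are bounded operators on $\mathcal B$.

We fix $\lambda$ and look for a vector $c=(c_\mu)$ with $c_\lambda=1$. The
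$\lambda$-component of the eigenvalue equation forces us to set
$\phi_{\lambda,m}=s^{\|\lambda-m\|}(1+(V^mc)_\lambda)$. The function $m\mapsto\|\mu-m\|$
determines $\mu$, since its second differences are twice the multiplicities of the
entries. For each $\mu\neq\lambda$, we can therefore choose $m=m(\mu)$ such that
$\tau=s^{\|\mu-m\|-\|\lambda-m\|}$ is a nonzero power of $s$. The $\mu$-component of the
eigenvalue equation for this one operator $\Q_m$ is
\begin{equation}\label{fix}
c_\mu=\frac{\tau\,(V^mc)_\mu-c_\mu\,(V^mc)_\lambda}{1-\tau}.
\end{equation}
Both $|\tau/(1-\tau)|$ and $|1/(1-\tau)|$ are at most $1/(1-|s|)$. On the ball
$\sum_{\mu\neq\lambda}\rho^{\|\mu-\lambda\|}|c_\mu|\leq1$, the norm and the Lipschitz
constant of the right-hand side of \eqref{fix} are thus at most $4\epsilon/(1-|s|)$.
The contraction principle gives a holomorphic solution, with the estimates in \eqref{bP}
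and \eqref{eig}.

It remains to show that all the vectors $r^m=(\Q_m-\phi_{\lambda,m})\bP_\lambda$ vanish.
By construction, $r^m_\lambda=0$ and $r_\mu^{m(\mu)}=0$, while commutativity gives
$$
(\Q_m-\phi_{\lambda,m})\,r^{m'}=(\Q_{m'}-\phi_{\lambda,m'})\,r^{m}.
$$
Suppose that the $r^m$ are not all zero. Take the lowest degree occurring in any of their
Taylor expansions in $p,q$, and let $\hat r^m$ be the parts of this degree. Then
$$
\bigl(s^{\|\mu-m\|}-s^{\|\lambda-m\|}\bigr)\hat r_\mu^{m'}
=\bigl(s^{\|\mu-m'\|}-s^{\|\lambda-m'\|}\bigr)\hat r_\mu^{m}.
$$
The choice $m=m(\mu)$ gives $\hat r^{m'}_\mu=0$ for all $m'$ and $\mu$. This contradiction
proves the claim.

The operators $\Q_m$ preserve the degree, so $\bP_\lambda$ is homogeneous of degree
$|\lambda|$. Since $\Q_{m+1}X=X\Q_m$, we can choose the integers $m(\mu)$ compatibly with
the shift $\lambda\to\lambda+1$. Then $\bP_{\lambda+1}=X\bP_\lambda$ and
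$\phi_{\lambda+1}(a)=a\phi_\lambda(a)$. By \eqref{bP}, the map
$P_\lambda\mapsto\bP_\lambda$ is close to the identity on $\mathcal B$. It is therefore
invertible, and the $\bP_\lambda$ span a dense subspace of the continuous symmetric
functions on $\T^N$. By the choice of $\rho$, bound \eqref{bound} also holds for
$\bP_\lambda$ in the domain $|s|^N\leq|x_i|\leq|s|^{-N}$, and
\begin{equation}\label{specP}
\bP_\lambda(s^{N-1},\ldots,s^{1-N})=s^{-\langle\lambda\rangle}
\bigl(b_0/b_\lambda+O(\epsilon)\bigr).
\end{equation}

The operators $K\Q_mK^{-1}$ are symmetric with respect to the bilinear form
$\int_{\T^N}f(y)f'(y^{-1})\Delta(y)\,dy$, and their eigenvalues separate different
$\lambda$. The $\Psi_\lambda$ are therefore orthogonal. Taking Fourier coefficients with
respect to $A$, we find that for $\lambda_N=\mu_N=0$,
\begin{equation}\label{orth}
\int_{Y=A}\Psi_\lambda(y)\Psi_\mu(y^{-1})\Delta(y)\,dy=\cN_\lambda\,\delta_{\lambda\mu},
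\qquad \cN_\lambda=\frac{(1-t)^{-N-1}}{b_\lambda}+O(\epsilon).
\end{equation}
For the last estimate, we expand the ratio of $K^2\Delta$ to its value at $p=q=0$ in the
same way as $G$, and use the Pieri rule and \eqref{orth0}. We now fix $\epsilon$ so small
that $\cN_\lambda$ and the bracket in \eqref{specP} are bounded away from zero.

As a consequence, for $x,y\in\T^N$ we have
\begin{equation}\label{cauchy}
H(x|y)=\sum_{\lambda_N=0}\cN_\lambda^{-1}\phi_\lambda(Y/X)\,\Psi_\lambda(x)\Psi_\lambda(y^{-1}).
\end{equation}
Indeed, \eqref{eig} gives
$\phi_\lambda(a)=O\bigl((1+\lambda_1-\lambda_N)|s|^{\lambda_1-\lambda_N}\bigr)$, so the
series converges uniformly. By \eqref{eig} and \eqref{orth}, the two sides have the same
integrals against all $\Psi_\mu(y)\Delta(y)$ over each coset $Y=A$. They are therefore
equal. For $N=1$, this formula is trivially true, with $\phi_0=H$.

\section{Contiguous relations for the eigenfunctions}

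A string of length $l$ with center $w\in\T$ is the tuple
$$
[w]_l=(s^{l-1}w,\,s^{l-3}w,\ldots,s^{1-l}w).
$$
A puncture is a collection of strings $x=([w_1]_{l_1},\ldots,[w_n]_{l_n})$ with $l_i\geq1$
and $l_1+\dots+l_n=N$. It is called full if all $l_i=1$. Following \cite{GRRY2,GRR}, we
extend the definitions of $K$ and $\Psi_\lambda$ to punctures by
\begin{equation}\label{Kx}
K(x)=\prod_{i,j=1}^n\ \prod_{k=0}^{\min(l_i,l_j)-1}\Gamma\bigl(s^{l_i+l_j-2k}w_i/w_j\bigr),
\qquad \Psi_\lambda(x)=K(x)\bP_\lambda(x).
\end{equation}
Let $x'$ be obtained from $x$ by decreasing each $l_i$ by one, and let $w'$ be the tuple
of those $w_i$ for which $l_i=1$. The eigenfunctions satisfy the recurrence relation
\begin{equation}\label{rec}
\phi_\lambda(a)\Psi_\lambda(x)=\int_{Z=aW}H(w'|z)\,\Psi_\lambda(x',z)\,\Delta(z)\,dz,
\end{equation}
where $z\in\T^n$ and $W=w_1\cdots w_n$. This is a rigorous form of the closing of
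punctures by residues in \cite{GRR}.

To prove \eqref{rec}, we evaluate the equation
$\Q_m\bP_\lambda=\phi_{\lambda,m}\bP_\lambda$ at the point $x$. By \eqref{eig0}, the
functional $\mathsf E_{sx,s/x}$ extends continuously from Laurent polynomials to
$\mathcal B$, and \eqref{Qm} remains valid at this point. Up to the order of entries,
$$
sx=\bigl(x',\,(s^{l_i}w_i)_{i}\bigr),\qquad s/x=\bigl(1/x',\,(s^{l_i}/w_i)_{i}\bigr).
$$
Applying \eqref{freeze} $N-n$ times fixes $N-n$ of the integration variables at the
entries of $x'$. It leaves the $n$-fold integral \eqref{E} with $\alpha_i=s^{l_i}w_i$ and
$\beta_i=s^{l_i}/w_i$. This reduction extends to $\mathcal B$ by continuity. In $G$, all
the factors involving an index $i$ with $\alpha_i=y_i=1/\beta_i$ cancel. Combining the
remaining ones with the integrand of \eqref{E}, we obtain
$$
\phi_{\lambda,m}\bP_\lambda(x)=\kappa\int_{\T^n}\Bigl(\frac WZ\Bigr)^m
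\frac{\prod_{i,j}\Gamma\bigl(s^{l_i}(w_i/z_j)^{\pm1}\bigr)}
{\prod_{i,j}\Gamma(s^{l_i+l_j}w_i/w_j)}\,K(z)\,\bP_\lambda(x',z)\,\Delta(z)\,dz.
$$
On the other hand, definition \eqref{Kx} gives
\begin{align*}
K(x)&=K(x')\prod_{i,j}\Gamma(s^{l_i+l_j}w_i/w_j),\\
K(x',z)&=K(x')K(z)\prod_{i:\,l_i>1}\prod_j\Gamma\bigl(s^{l_i}(w_i/z_j)^{\pm1}\bigr).
\end{align*}
The two sides of \eqref{rec} thus have the same Fourier coefficients in $a$, which
proves it.

The case of one long string is particularly simple. For $v\in\T^k$, where
$0\leq k\leq N$, and $l=N-k$, we set
\begin{equation}\label{F}
F_\lambda(v)=K([1]_l)\,K(v)\prod_{j=1}^k\Gamma(s^{l+1}v_j^{\pm1})\;\bP_\lambda([1]_l,v).
\end{equation}
This is $\Psi_\lambda([1]_l,v)$ for $k<N$ and $H(v)\Psi_\lambda(v)$ for $k=N$. For $k=0$,
it is the number $d_\lambda=\Psi_\lambda([1]_N)$, which is nonzero by \eqref{specP}.
Relation \eqref{rec} becomes $[\M_k(aW)F_\lambda](w)=\phi_\lambda(a)F_\lambda(w)$ for
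$w\in\T^{k-1}$. Solving this recurrence, we find
\begin{equation}\label{sep}
[\mathrm S_kF_\lambda](a_1,\ldots,a_k)=d_\lambda\,\phi_\lambda(a_1)\cdots\phi_\lambda(a_k).
\end{equation}
In particular, $F_\lambda(a)=d_\lambda\phi_\lambda(a)$ for $k=1$. The corresponding
puncture $\hat a=([1]_{N-1},a)$ is called simple. Formula \eqref{sep} is an elliptic
counterpart of the separation of variables for the $A_2$ Macdonald polynomials \cite{KS}
and of the factorized separation chain for the Jack polynomials \cite{KMS}.

\section{The index of a punctured surface}

For a genus $\sg\geq0$ and punctures $x^{(1)},\ldots,x^{(r)}$ with
$X^{(1)}\cdots X^{(r)}=1$, we define
\begin{equation}\label{index}
I_{\sg}(x^{(1)},\ldots,x^{(r)})=\sum_{\lambda_N=0}
\cN_\lambda^{\sg-1}\,d_\lambda^{2-2\sg-r}\prod_{i=1}^r\Psi_\lambda(x^{(i)}).
\end{equation}
This expression has the form proposed in \cite{GRRY2,GRR}. Let $h_j(x)$ be the sum of the
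$j$ largest exponents of $s$ among the entries of $x$. Equivalently,
\begin{equation}\label{hj}
h_j(x)=\max\Bigl\{\sum_ij_i(l_i-j_i):\ j_i\in\Z,\ 0\leq j_i\leq l_i,\ \sum_ij_i=j\Bigr\}.
\end{equation}
We have
$\max_\sigma|x^{\sigma\lambda}|=\prod_j|s|^{-(\lambda_j-\lambda_{j+1})h_j(x)}$. It follows
from \eqref{bound}, \eqref{specP}, and \eqref{orth} that the terms of \eqref{index}
decrease exponentially, provided that
\begin{equation}\label{conv}
\sum_{i=1}^rh_j(x^{(i)})<(2\sg-2+r)\,j(N-j),\qquad j=1,\ldots,N-1.
\end{equation}
Because the inequalities are strict, the convergence is uniform when the centers vary in a
complex neighborhood of the torus. Hence $I_\sg$ is real analytic in the centers and
holomorphic in $s,p,q$. For full punctures, $h_j=0$, and \eqref{conv} reduces to
$2\sg-2+r>0$.

The function $I_\sg$ is symmetric in the punctures, and in the strings of each puncture.
By homogeneity, it is unchanged when the punctures are multiplied by scalars whose product
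is $1$. Termwise integration with the help of \eqref{orth} gives the gluing rules
\begin{equation}\label{glue}
\begin{aligned}
\int I_{\sg}(\mathbf x,y)\,I_{\sg'}(y^{-1},\mathbf x')\,\Delta(y)\,dy
&=I_{\sg+\sg'}(\mathbf x,\mathbf x'),\\
\int_{Y=1} I_{\sg}(\mathbf x,y,y^{-1})\,\Delta(y)\,dy&=I_{\sg+1}(\mathbf x).
\end{aligned}
\end{equation}
Here $y$ is a full puncture, $\mathbf x$ and $\mathbf x'$ are lists of punctures, and the
indices on the left are assumed to satisfy \eqref{conv}. In the first line, $Y$ is fixed
by the product condition.

Since $\Psi_\lambda(\hat a)=d_\lambda\phi_\lambda(a)$, a sphere with $k$ simple punctures
and two further ones has the index
\begin{equation}\label{simple}
I_0(x,y^{-1},\hat a_1,\ldots,\hat a_k)=\sum_{\lambda_N=0}\cN_\lambda^{-1}
\Psi_\lambda(x)\Psi_\lambda(y^{-1})\prod_{j=1}^k\phi_\lambda(a_j),
\end{equation}
where $Y=a_1\cdots a_kX$. Let $x$ consist of the strings $[w_i]_{l_i}$ and $y$ of the
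strings $[\tilde w_i]_{\tilde l_i}$, with the maximal lengths $l$ and $\tilde l$. For
$k\geq l+\tilde l$, we have
\begin{multline}\label{quiver}
I_0(x,y^{-1},\hat a_1,\ldots,\hat a_k)\\
=\int\prod_{j=1}^{k-1}H(z^{(j-1)}|z^{(j)})\,H(w^{(j)}|z^{(j)})\,\Delta(z^{(j)})\,dz^{(j)}.
\end{multline}
Here $z^{(0)}$ is empty, and $w^{(j)}$ consists of the $w_i$ with $l_i=j$ and the
$\tilde w_i$ with $\tilde l_i=k-j$. The size and the product of $z^{(j)}$ are fixed as
follows. Together with those strings $[w_i]_{l_i-j}$ and $[\tilde w_i]_{\tilde l_i-k+j}$
whose lengths are positive, it forms a tuple of size $N$ with the product
$a_1\cdots a_jX$.

To derive \eqref{quiver}, we apply \eqref{rec} to each term of \eqref{simple}, first $l$
times to $x$, with the parameters $a_1,\ldots,a_l$, and then $k-1-l$ times to $y^{-1}$,
with the parameters $a_k,\ldots,a_{l+2}$. Since $k-1-l\geq\tilde l-1$, both punctures have
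become full, and only the factor $\phi_\lambda(a_{l+1})$ is left. The sum over $\lambda$
under the integral is now the uniformly convergent series \eqref{cauchy}, which gives the
result. The right-hand side of \eqref{quiver} is the index of the general superconformal
linear quiver with special unitary gauge groups.

We can now prove (A) and (B). We set $T_N(x,y,z)=I_0(x,y,z)$ for three full punctures.
The left-hand side of \eqref{ASG} is the result of applying $\mathrm S_{N-1}$ to
$T_N(x,y^{-1},(1,v))$ as a function of $v$. By \eqref{sep}, it equals \eqref{simple} with
$k=N-1$. By \eqref{cauchy} and \eqref{eig}, this is the right-hand side of \eqref{ASG}.
Thus $T_N$ solves the equation. Uniqueness and the explicit integral formula follow from
the inversion of $\mathrm S_{N-1}$ in Section 3. The permutation symmetries are those of
\eqref{index}. Finally, by \eqref{glue}, expression \eqref{assoc} equals
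$I_0(x^{(1)},\ldots,x^{(4)})$ and is symmetric. For $N=3$, uniqueness identifies $T_3$ with
the solution found in \cite{GRRY}.

\section{A reflection formula for punctured spheres}

We consider a sphere with $r$ punctures and select a longest string in each of them.
Let $L_i$ be its length, let $k_i=N-L_i$, and let $u$ be the product of the centers of the
selected strings. After division by the selected center, the $i$th puncture takes the form
$([1]_{L_i},v^{(i)})$, where $v^{(i)}$ is a collection of strings of total length $k_i$.
By homogeneity, the index equals
$$
I^{(N)}(u;v^{(1)},\ldots,v^{(r)})=\sum_{\lambda_N=0}u^{|\lambda|}\,\cN_\lambda^{-1}
d_\lambda^{2-r}\prod_{i=1}^r\Psi_\lambda([1]_{N-k_i},v^{(i)}),
$$
where $u^NV^{(1)}\cdots V^{(r)}=1$. We abbreviate it as $I^{(N)}(u;v)$, and use the same
notation when the displayed strings are not the longest ones or are empty.
\emph{Suppose that the indices below satisfy \eqref{conv}. If $k_1+\dots+k_r=2N$, then}
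\begin{equation}\label{refl}
I^{(N)}(u;v)=I^{(N)}(u^{-1};uv).
\end{equation}
\emph{If $k_1+\dots+k_r=2N-1$, then}
\begin{equation}\label{refl2}
I^{(N)}(u;v)=H(u)\prod_{w}H(uw)\;I^{(N-1)}(u^{-1};uv),
\end{equation}
\emph{where $w$ runs over the centers of the strings of length $L_i$ in $v^{(i)}$, for all
$i$.} The second formula splits off free hypermultiplets and relates the indices of types
$A_{N-1}$ and $A_{N-2}$. Note that $I^{(1)}=1$.

We first treat tuples $v^{(i)}\in\T^{k_i}$ with $k_i\leq N$, and set
$$
\mathcal Z_N(u;v^{(1)},\ldots,v^{(r)})=\sum_{\lambda_N=0}u^{|\lambda|}\,\cN_\lambda^{-1}
d_\lambda^{2-r}\prod_{i=1}^rF_\lambda(v^{(i)}).
$$
Let $N'=\sum_ik_i-N$ be equal to $N$ or $N-1$. We claim that
\begin{equation}\label{hook}
\mathcal Z_N(u;v)=H(u)^{N-N'}\,\mathcal Z_{N'}(u^{-1};uv)
\end{equation}
whenever both series satisfy \eqref{conv}. Let us apply $\mathrm S_{k_i}$ to each group of
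variables $v^{(i)}$. By \eqref{sep} and \eqref{scale}, equality \eqref{hook} becomes
\begin{equation}\label{allsimple}
\Phi_N(u;a)=H(u)^{N-N'}\,\Phi_{N'}(u^{-1};ua),
\end{equation}
where $a$ is the list of all $N+N'$ new variables and
$$
\Phi_N(u;a)=\sum_{\lambda_N=0}u^{|\lambda|}\,\cN_\lambda^{-1}d_\lambda^{2}\prod_{j}\phi_\lambda(a_j).
$$
The operators $\mathrm S_k$ have no zero modes, so \eqref{hook} is equivalent to
\eqref{allsimple}. But \eqref{allsimple} depends only on the sum of the $k_i$. It is
therefore enough to verify \eqref{hook} for one choice of $(k_1,\ldots,k_r)$ with the
given sum.

For the sum $2N$, we choose $(N-1,N,1)$. By \eqref{cauchy},
$$
\mathcal Z_N(u;v,v',a)=H(v')\,H(uv')\prod_{i,j}H(uv_iv'_j).
$$
The substitution $(u,v,v')\to(u^{-1},uv,uv')$ permutes the first two factors and fixes the
last one, as required. For the sum $2N-1$, we choose $(N-1,N-1,1)$. Formula
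\eqref{cauchy} for $N$ and for $N-1$ gives
\begin{align*}
\mathcal Z_N(u;v,v',a)&=H(u)\,H(uv)\,H(uv')\prod_{i,j}H(uv_iv'_j),\\
\mathcal Z_{N-1}(u;v,v',a)&=H(v)\,H(v')\prod_{i,j}H(uv_iv'_j).
\end{align*}
Equality \eqref{hook} is again immediate, and the claim is proved.

We now pass to arbitrary strings. The factors $K(v^{(i)})$ in \eqref{F} are invariant
under scaling, and we cancel them from the two sides of \eqref{hook}. Each entry $ws^e$ of
the strings in $v^{(i)}$ is then replaced by $w\exp(\eta e\log s)$, where $\eta$ is a
complex parameter. This does not change $V^{(i)}$. For real $\eta$, the sum of the $j$
largest exponents in a puncture is an even convex function of $\eta$. It is therefore
largest on $[0,1]$ at $\eta=1$, and \eqref{conv} ensures that both series converge
uniformly in a complex neighborhood of $[0,1]$. The two sides are meromorphic there. They
agree for small $\eta$ with $\eta\log s$ purely imaginary, where the variables lie on the
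torus. Hence they agree at $\eta=1$.

At this point, a string $[w]_m$ turns the product of the factors
$\Gamma(s^{l+1}v_j^{\pm1})$ in \eqref{F} into
$$
\prod_{k=0}^{m-1}\Gamma(s^{l+m-2k}w^{\pm1}).
$$
For $m\leq l$, this is exactly the part of \eqref{Kx} that couples $[1]_l$ to $[w]_m$.
For $m=l+1$, it is that part multiplied by $H(w)$. The latter case occurs only in the
right-hand side with $N'=N-1$, for the strings of length $L_i$. We finally multiply both
sides by the scale-invariant factors $K(v^{(i)})$, now defined by \eqref{Kx}. This gives
\eqref{refl} and \eqref{refl2}.

\section{Exceptional Weyl groups}

We order the strings $[w_{i,j}]_{l_{i,j}}$ of the $i$th puncture so that
$l_{i,1}\geq l_{i,2}\geq\cdots$. Following \cite{BTX}, we attach a star-shaped graph with
$r$ legs to the sphere. The central node has the label $N$. The $j$th node of the $i$th
leg has the label $N-l_{i,1}-\dots-l_{i,j}$, as long as this number is positive. A node is
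balanced if twice its label equals the sum of the labels of its neighbors.

We assign the variable $u=\prod_iw_{i,1}$ to the central node and the variable
$w_{i,j+1}/w_{i,j}$ to the $j$th node of the $i$th leg. The index is a function of these
variables. The simple reflection at a node inverts its variable and multiplies the
variables of the neighbors by the old value. A node on a leg is balanced exactly when
$l_{i,j}=l_{i,j+1}$, and its reflection permutes the two strings. The central node is
balanced exactly when $\sum_ik_i=2N$, and its reflection is the transformation in
\eqref{refl}. This proves the first part of (C).

Let $(m_1,m_2,m_3)$ be $(3,3,3)$, $(2,4,4)$, or $(2,3,6)$, and let $N=nm_3$. We take three
punctures, the $i$th of which has $m_i$ strings of length $N/m_i$. Since
$\sum_i1/m_i=1$, all the nodes are balanced. The graph is the affine Dynkin diagram of
type $E_6$, $E_7$, or $E_8$. If $j_i$ is the least nonnegative residue of $j$ modulo $m_i$,
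then \eqref{hj} gives
$$
h_j(x^{(i)})=\frac{j(N-j)-j_i(m_i-j_i)}{m_i}.
$$
Hence $\sum_ih_j(x^{(i)})\leq j(N-j)$, with equality only if $m_3$ divides $j$. For $n=1$,
there is no such $j<N$, and \eqref{conv} holds. These three spheres define the
Minahan--Nemeschansky theories of rank one, the first of which is $T_3$.

For $n>1$, we follow \cite{GR} and split one string of length $n$ in the third puncture
into strings of lengths $n-1$ and $1$. The resulting sphere describes the theory of rank
$n$ together with one free hypermultiplet. In \eqref{hj}, the contribution $i(n-i)$ of $i$
entries of that string is unchanged for $i=0$ and $i=n$. For $0<i<n$, it is replaced by the
strictly smaller number $\max\{i(n-1-i),(i-1)(n-i)\}$. For $j=m_3i$, the original maximum
is attained only by taking $i$ entries from every string, so $h_j$ strictly decreases.
Thus \eqref{conv} holds for every $n$.

All nodes of the affine diagram remain balanced, except for the last node of the third
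leg, which is the affine node. They form the Dynkin diagram of type $E_6$, $E_7$, or
$E_8$. The index is therefore invariant under the corresponding Weyl group in every rank,
which completes the proof of (C).

\section{Conclusion}

Contiguous relations in two nomes give an explicit left inverse of the multivariate
operator $\M_n(A)$. Combined with a uniform construction of the eigenfunctions of the
$\Q$-operator, this inverse yields the full index of $T_N$ for all $N$, its S-duality
properties, and the exceptional symmetries. It also gives an expression for the $E_8$
index in terms of integrals: by \eqref{index}, one divides $T_6$ by its three factors $K$,
continues the result to strings, and multiplies by the factors \eqref{Kx}.

The inversion relation holds for $0<|p|,|q|<|t|$, whereas the indices have been
constructed only for small $p,q$. This determines all their expansion coefficients, and
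the identities persist under any analytic continuation of their two sides. We have not
proved that every function \eqref{index} continues holomorphically to the whole domain
$|p|,|q|<1$, $|pq|<|t|<1$. The iterated integral for $T_N$ is a natural tool for this
question. The theories of types $D$ and $E$ are also outside our treatment, since they
require other kernels in place of \eqref{M} and \eqref{Q}.

\end{document}
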